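\documentclass[11pt,reqno]{amsart}

\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,urlcolor=blue,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}{Conjecture}

\newcommand{\scal}{\mathrm{Sc}}
\newcommand{\mc}{\mathrm{H}}
\newcommand{\ms}{M\backslash S}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Spin}{\mathrm{Spin}}
\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Scalar curvature on five manifolds with codimension three singularities}
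\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a closed oriented five-manifold with non-spin universal cover admits a smooth metric of positive scalar curvature as soon as it admits an $L^\infty$-metric of positive scalar curvature with singularities of codimension three. This is the obstruction part of Schoen's conjecture for these manifolds, with no assumption on the fundamental group or on the position of the singular set. For spin five-manifolds the same holds up to one explicit bordism class, that of $S^1\times K3$. In dimensions six and seven we prove the obstruction part for spin manifolds and for oriented manifolds with non-spin universal cover, provided that loops in the singular set are contractible in the manifold. The main step simplifies a $\mu$-bubble surrounding the singular set by a bordism of positive scalar curvature.
\end{abstract}

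\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

An \emph{$L^\infty$-metric} on a closed manifold $M$ is a measurable Riemannian metric $g$ which lies between two positive multiples of a smooth metric. Schoen conjectured that singularities of such a metric in codimension three cannot be used to create positive scalar curvature (psc); see \cite[Conjecture 1.5]{lm19}.

\begin{conjecture}[Schoen]\label{conj}
Let $M$ be a closed manifold which admits no psc metric, and let $S\subset M$ be a closed submanifold of codimension at least three. If an $L^\infty$-metric $g$ is smooth with $\scal_g\geq0$ on $\ms$, then $g$ is Ricci-flat on $\ms$ and extends smoothly to $M$.
\end{conjecture}

Following \cite{cfz}, we call the assertion that $g$ is Ricci-flat on $\ms$ the \emph{obstruction part} of the conjecture. Li and Mantoulidis \cite{lm19} proved the conjecture in dimension three. In dimension four, Kazaras \cite{kaz24} treated enlargeable manifolds, and Kumar and Zhang \cite{kz26} recently treated spin manifolds of non-zero signature. Cecchini, Frenck and Zeidler \cite{cfz} found counterexamples in every dimension $n\geq8$.

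In dimensions $n\geq5$, the positive results for general $L^\infty$-metrics that we know of each show that one particular obstruction to psc survives the singularities. This has been done for tori \cite{wwx26}, for enlargeable manifolds \cite{bz26}, and for part of the Rosenberg index when $S$ is finite \cite{cfz}. There are also results for metrics which are continuous or close to a smooth metric; see \cite{as26}. It is not known which five-manifolds admit psc metrics, so the conjecture cannot at present be proved by going through a list of obstructions. We produce a smooth psc metric instead.

A \emph{finite $d$-complex} in $M$ will mean a subcomplex of dimension at most $d$ of a smooth triangulation. Every closed submanifold of dimension at most $d$ is one. A manifold is \emph{totally non-spin} if its universal cover is not spin. For connected $M$ with fundamental group $\pi$, we write $[M]$ for the class of the classifying map in $\Omega^{\SO}_n(B\pi)$ or $\Omega_n^{\Spin}(B\pi)$. A bordism class is \emph{psc} if it has a representative which admits a psc metric. If $n=5$ and $\gamma\in H_1(M;\ZZ)$, then $\gamma\times[K3]\in\Omega^{\Spin}_5(B\pi)$ denotes the class of $S^1\times K3$, mapped to $B\pi$ by a loop representing $\gamma$.

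\begin{theorema}\label{thm:A}
Let $M$ be a closed connected oriented five-manifold and let $S\subset M$ be a finite $2$-complex. Suppose that $M$ has an $L^\infty$-metric which on $\ms$ is smooth, has $\scal\geq0$, and is not Ricci-flat. Then:
\begin{enumerate}
\item The class $[M]\in\Omega_5^{\SO}(B\pi)$ is psc. In particular, if $M$ is totally non-spin, then $M$ admits a smooth psc metric.
\item If $M$ is spin, then $[M]-\gamma\times[K3]\in\Omega_5^{\Spin}(B\pi)$ is psc for some $\gamma$ in the image of $H_1(S;\ZZ)\to H_1(M;\ZZ)$.
\end{enumerate}
\end{theorema}

\begin{theorema}\label{thm:B}
Let $M$ be a closed connected oriented five-manifold which admits no psc metric, and let $S\subset M$ be a finite $2$-complex. Assume one of the following.
\begin{enumerate}
\item $M$ is totally non-spin.
\item $M$ is spin and $H_1(S;\ZZ)\to H_1(M;\ZZ)$ is zero.
\item $M$ is spin, $H_1(M;\ZZ)$ is torsion-free, and $x\cup p_1(M)=0$ for all $x\in H^1(M;\ZZ)$.
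\end{enumerate}
Then every $L^\infty$-metric which is smooth with $\scal\geq0$ on $\ms$ is Ricci-flat on $\ms$.
\end{theorema}

\begin{remark}\label{rem:skeleton}
In dimension four, Kumar and Zhang reduce the conjecture to the non-existence of complete uniformly psc metrics on $\ms$. This route is not available for Theorem \ref{thm:A}. The complement of the $2$-skeleton of \emph{any} closed five-manifold is the interior of a handlebody with handles of index at most two, so it has a complete uniformly psc metric by \cite{gaj87}. Our proof uses the $L^\infty$ bound a second time, to control a map to $S$.
\end{remark}

\subsection{Dimensions six and seven, and complete metrics}
When the singular set does not see the fundamental group, a shorter argument covers all of the dimensions five, six and seven. It also applies to complete metrics, without uniform positivity.

\begin{theorema}\label{thm:C}
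Let $M$ be a closed connected oriented manifold of dimension $5\leq n\leq7$ which is spin or totally non-spin. Let $S\subset M$ be a finite $(n-3)$-complex such that every loop in $S$ is contractible in $M$. Then $M$ admits a smooth psc metric if either
\begin{enumerate}
\item $M$ has an $L^\infty$-metric which on $\ms$ is smooth, has $\scal\geq0$, and is not Ricci-flat; or
\item $\ms$ has a complete psc metric.
\end{enumerate}
\end{theorema}

In particular, the obstruction part of Conjecture \ref{conj} holds for these manifolds when the singularities are isolated. This fails in dimension eight \cite{cfz}. We also obtain a five-dimensional counterpart of \cite[Theorem A]{kz26}.

\begin{theorema}\label{thm:D}
Let $M$ be a closed connected oriented five-manifold and let $S\subset M$ be a finite $1$-complex. If $\ms$ has a complete uniformly psc metric, then both conclusions of Theorem \ref{thm:A} hold.
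\end{theorema}

It is announced in \cite[\S1.3]{kz26} that $(K3\backslash\{p\})\times S^1$ has a complete uniformly psc metric. Granting this, the term $\gamma\times[K3]$ cannot be dropped from Theorem \ref{thm:D}. The theorem says that for spin manifolds this example is the only phenomenon of its kind.

\subsection{Overview of the argument}
We first surround $S$ by a $\mu$-bubble $\Sigma$. It bounds a compact domain $W\subset\ms$ which is psc in a spectral sense. One would like to cap off $W$ by a psc filling of $\Sigma$ lying over $S$. However, $\Sigma$ is a four-manifold, and neither psc four-manifolds nor their psc bordism classes have been classified. We get around this in two steps.

The first step makes the map $\Sigma\to S$ null-homotopic by a psc bordism. We cut $\Sigma$ along psc three-manifolds and cap off the pieces. Cuts over the $2$-cells of $S$ are made by $\mu$-bubbles. This is possible because the curvature of $\Sigma$ is large while the map to $S$ varies at a bounded rate. What remains lies over a graph, and is cut along least-area hypersurfaces in the universal cover. The caps come from Theorem \ref{thm:fill}, which says that every psc spin three-manifold over a graph bounds a psc spin four-manifold over that graph.

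The second step disposes of the resulting psc four-manifold, about which we still know nothing. It bounds the psc manifold that we have just built. Since its map to $B\pi$ is now constant, we may use a second copy of that manifold, \emph{with the constant map}, as the filling. The resulting closed psc manifold differs from $M$ by a bordism class coming from $S$, and these classes are easily listed.

Several ingredients are known in some form. The passage from $\scal\geq0$ to $\scal>0$ is from \cite{lm19}. The conformal argument in \S\ref{sec:conf} is a variant of the blow-up arguments in \cite{lm19,kaz24,bz26}. Positivity of the Robin form on the inside of a $\mu$-bubble appears in \cite{wz26,chen26}. Kazaras \cite{kaz24} constructed \emph{oriented} psc fillings of psc three-manifolds from ALE spaces; we need spin fillings, and use a different construction. The least-area argument follows \cite{fhs83} and the minimal surface proof of Stallings' theorem suggested by Gromov. Comparison with the trivial group is used at the level of the Rosenberg index in \cite{cfz}.

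\subsection{What is not proved}
We do not prove that the Ricci-flat metrics in Theorem \ref{thm:B} extend smoothly across $S$. If $M$ is not spin but its universal cover is, Theorem \ref{thm:A} gives a psc metric only on the connected sum of $M$ with the non-trivial $S^3$-bundle over $S^2$. In dimensions six and seven we do not treat singular sets containing essential loops. Finally, we do not decide whether the punctured $K3$ surface has a complete psc metric which is not uniformly psc, a question left open by \cite{kz26,chen26}.

\subsection{Organisation}
Section \ref{sec:pos} sets up the spectral notion of positivity and shows how to cut along $\mu$-bubbles. Section \ref{sec:conf} constructs $W$ from an $L^\infty$-metric. Section \ref{sec:fill} constructs the fillings of three-manifolds. Section \ref{sec:four} simplifies positive four-manifolds over $2$-complexes. The theorems are proved in Section \ref{sec:final}.

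\section{Positive manifolds and $\mu$-bubbles}\label{sec:pos}

\subsection{Notation and conventions}
The mean curvature $\mc$ of a boundary is the sum of the principal curvatures for the outward normal, so it is positive for a Euclidean ball. For a compact Riemannian manifold $P$, put
\[
Q_P(v)=\int_P\bigl(4|\nabla v|^2+\scal\,v^2\bigr)+2\int_{\partial P}\mc\,v^2 .
\]

\begin{definition}
We call $P$ \emph{positive} if $Q_P(v)>0$ for all non-zero $v\in H^1(P)$. If $P$ is closed, $\lambda(P)$ denotes the lowest eigenvalue of $-4\Delta+\scal$. A \emph{positive bordism} between closed positive manifolds is a positive manifold bounded by them whose metric is a product near the boundary.
\end{definition}

A psc manifold with minimal boundary is positive. For closed manifolds there is a converse up to conformal change.

\begin{lemma}\label{lem:conf}
Let $(N,g)$ be closed and positive, of dimension $k\geq3$. Then $g$ is joined through positive metrics to a psc metric $\hat g=e^{-2f/(k-1)}g$ satisfying
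\begin{equation}\label{eq:hat}
e^{-2f/(k-1)}\,\scal_{\hat g}\geq\lambda(N)+\tfrac1{k-1}|\nabla f|^2_g .
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $N$ is connected. Write the first eigenfunction as $e^{-f/2}$, so that $\scal+2\Delta f-|\nabla f|^2=\lambda(N)$. For $0\leq s\leq1$, put $g_s=e^{-2sf/(k-1)}g$ and $f_s=(1-s)f$. The conformal transformation laws give
\[
e^{-2sf/(k-1)}\bigl(\scal_{g_s}+2\Delta_{g_s}f_s-|\nabla f_s|_{g_s}^2\bigr)=\lambda(N)+\frac{s(2-s)}{k-1}|\nabla f|_g^2 .
\]
Thus $e^{-f_s/2}$ is a positive strict supersolution of $-4\Delta_{g_s}+\scal_{g_s}$, and $g_s$ is positive. Take $\hat g=g_1$.
\end{proof}

We shall glue positive manifolds along isometric boundary components. In normal coordinates the resulting metric is Lipschitz. The form $Q$ makes sense for such metrics, as in \cite{ll15}. Indeed, relative to a smooth background metric $g_0$,
\[
\scal_g\,d\vol_g=(\operatorname{div}_{g_0}B_g+F_g)\,d\vol_{g_0},
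\]
where $B_g$ is linear and $F_g$ is at most quadratic in $\nabla^{g_0}g$, with coefficients depending smoothly on $g$. We integrate the divergence by parts. For a glued metric, this produces twice the sum of the two outward mean curvatures along each seam. Hence $Q$ is the sum of the forms of the pieces.

\begin{lemma}\label{lem:glue}
Fix $p$ larger than the dimension.
\begin{enumerate}
\item A manifold glued from positive manifolds has smooth positive metrics which are arbitrarily $W^{1,p}$-close to the glued metric and agree with it away from the seams.
\item Let $g_s$, $0\leq s\leq1$, be a $W^{1,p}$-continuous path of positive Lipschitz metrics on a closed manifold $N$, with $g_0$ and $g_1$ smooth. Then $N\times[0,1]$ is a positive bordism between $(N,g_0)$ and $(N,g_1)$ for a suitable metric.
\end{enumerate}
\end{lemma}

\begin{proof}
The maps $g\mapsto B_g\in L^p$ and $g\mapsto F_g\in L^{p/2}$ are continuous on $W^{1,p}$. By the Sobolev and Rellich theorems, $Q$ depends continuously on $g$ as a bounded form on $H^1$, and it is coercive when it is positive. So positivity is an open condition, and (1) follows by mollifying near the seams.

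For the same reason, we may assume in (2) that the path is smooth and is constant near its ends. The metric $dx^2+g_{x/L}$ on $N\times[0,L]$ has scalar curvature $\scal_{g_{x/L}}+O(L^{-2})$. Integrating over the slices shows that it is positive for large $L$.
\end{proof}

\subsection{The two sides of a $\mu$-bubble}

\begin{prop}\label{prop:bubble}
Let $P$ be a psc manifold without boundary, of dimension $4\leq k\leq7$. Suppose that $P=P_+\cup\mathcal B\cup P_-$, where $P_\pm$ are disjoint closed smooth domains and $\mathcal B$ is the compact band between them. Let $\mu$ be smooth in the interior of $\mathcal B$, with $\mu\to\pm\infty$ at $\partial P_\pm$ and
\begin{equation}\label{eq:riccati}
\scal+\mu^2-2|\nabla\mu|\geq\lambda_0>0 .
\end{equation}
Then there is a closed, possibly empty, hypersurface $Y$ in the interior of $\mathcal B$ which divides $P$ into domains $W_\pm\supset P_\pm$. It satisfies $\lambda(Y)\geq\lambda_0$, and each of $W_\pm$ which is compact is positive.
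\end{prop}

\begin{proof}
Let $W_+$ minimise the functional $|\partial W|-\int_W\mu$, normalised by a reference domain. A minimiser exists, and its boundary $Y$ is smooth and lies in the interior of $\mathcal B$; see \cite[Proposition 2.1]{zhu21} or \cite[Proposition 12]{cl24}. The first variation gives $\mc=\mu$ on $Y=\partial W_+$. The second variation and the Gauss equation give
\[
\int_Y 2|\nabla v|^2+\scal_Y\,v^2\geq\int_Y\bigl(\scal+\mu^2-2|\nabla\mu|\bigr)v^2 ,
\]
so $\lambda(Y)\geq\lambda_0$.

Suppose that $W_+$ is compact. Let $w\geq0$ be a Lipschitz function on $W_+$ vanishing near $P_+$. Compare $W_+$ with $W_+\backslash\{w>s\}$ and integrate over $s>0$. By the coarea formula,
\[
\int_Yw\leq\int_{W_+}\bigl(|\nabla w|+\mu w\bigr).
\]
Apply this to $w=\mu_-v^2$, where $v$ is smooth and $\mu_-=\max\{-\mu,0\}$ is extended by zero to $P_+$. We obtain
\[
2\int_Y\mu_-v^2\leq\int_{W_+}4\mu_-|v||\nabla v|+2|\nabla\mu_-|v^2-2\mu_-^2v^2
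\leq\int_{W_+}4|\nabla v|^2+\bigl(2|\nabla\mu_-|-\mu_-^2\bigr)v^2 .
\]
Since $\mc\geq-\mu_-$, it follows that
\[
Q_{W_+}(v)\geq\int_{W_+}\bigl(\scal+\mu_-^2-2|\nabla\mu_-|\bigr)v^2 .
\]
The expression in brackets is at least $\min\{\lambda_0,\min_{W_+}\scal\}$ almost everywhere. So $W_+$ is positive. The domain $W_-$ minimises the functional for $-\mu$, and the same argument applies to it.
\end{proof}

\subsection{Cutting and capping}
Let $Y$ be a closed two-sided hypersurface in a closed manifold $N$, and let $N_Y$ be $N$ cut open along $Y$. We call $Y$ \emph{admissible} if both $Y$ and $N_Y$ are positive. The hypersurfaces of Proposition \ref{prop:bubble} are admissible when $P$ is closed. So is any two-sided stable minimal hypersurface in a closed psc manifold, by the stability inequality.

A manifold or bordism \emph{over} a space $Z$ is one equipped with a map to $Z$. From now on, manifolds are either all oriented or all spin, and bordisms respect this structure.

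\begin{prop}\label{prop:cut}
Let $N$ be a closed positive manifold over $Z$, and let $Y\subset N$ be admissible. Let $V$ be a positive manifold over $Z$ with a product collar, whose boundary is $Y$ with its induced metric, structure and map. Then $N$ is positively bordant over $Z$ to the closed manifold obtained by capping off $N_Y$ with $V$ and $-V$, with a suitable positive metric.
\end{prop}

\begin{proof}
Write the metric near $Y$ as $dx^2+g_x$. For $L\geq0$, insert the cylinder $Y\times[-L,L]$ along $Y$. The new metric is $dx^2+g_{\sigma(x)}$, where $\sigma(x)=\operatorname{sgn}(x)\max\{|x|-L,0\}$. Identify these manifolds with $N$ by a smooth family of reparametrisations of $x$. We get a $W^{1,p}$-continuous path of Lipschitz metrics. They are positive because $N_Y$ and $Y$ are.

By Lemma \ref{lem:glue}, there is therefore a smooth positive metric with product collars on $N_Y$, which we denote by $A$, with the following property. For every $\ell>0$, the manifold $N$ is positively bordant, by a cylinder, to $A\cup(Y\times[0,\ell])$.

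Take a right-angled hexagon $E$ whose metric is a product near each side. Label its sides in order as $e_+,b_0,e_-,b_1,e,b_2$, and arrange that $e_+$ and $e_-$ have equal length. After scaling up $E$, its Gauss curvature is so small that $Q_{Y\times E}$ is positive. Attach $A\times I$ to $Y\times E$ along $Y\times e_\pm$, and attach $V\times I'$ along $Y\times e$. Here $I$ and $I'$ are intervals of the appropriate lengths.

The result is a smooth manifold with product collars. It is positive, since $Q$ is positive on each of the three pieces. One part of its boundary is $A\cup(Y\times b_0)$. The other is $A$ capped off with two copies of $V$, attached through $Y\times b_1$ and $Y\times b_2$; this is a union of positive pieces. Homotope the map on $N$ to be independent of $x$ near $Y$. Then the map to $Z$ and the orientation or spin structure extend over each piece by projection.
\end{proof}

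\section{The conformal argument}\label{sec:conf}

The following is the main result of this section. Its last inequality is the control which is missing in Remark \ref{rem:skeleton}.

\begin{theorem}\label{thm:trunc}
Let $(M,g_0)$ be a closed connected Riemannian manifold of dimension $5\leq n\leq7$, and let $S$ be a non-empty finite $(n-3)$-complex. Suppose that $M$ has an $L^\infty$-metric which on $\ms$ is smooth, has $\scal\geq0$, and is not Ricci-flat. Then there is a constant $C_0$ with the following property. For every neighbourhood $U$ of $S$ and every $\Lambda>0$, there are a compact smooth domain $W\subset\ms$ with $\overline{M\backslash W}\subset U$ and a positive metric $\tilde g$ on $W$ such that
\[
\lambda(\partial W,\tilde g)\geq\Lambda,\qquad g_0\leq C_0\,\tilde g\quad\text{along }\partial W .
\]
\end{theorem}

Throughout this section $a_n=4(n-1)/(n-2)\leq16/3$. We write $\asymp$ for two-sided bounds with constants independent of $U$, $\Lambda$ and the parameter $\delta$ introduced below.

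\subsection{The conformal factor}
We first reduce to an $L^\infty$-metric $g$ with $\scal_g\geq1$ on $\ms$, as in \cite{lm19}. It suffices to find an $L^\infty$-metric, smooth on $\ms$, and a bounded function $\sigma\leq\scal$, smooth on $\ms$, such that $-a_n\Delta+\sigma$ has positive first eigenvalue on $M$. Indeed, the first eigenfunction is bounded above and below by De Giorgi--Nash--Moser theory and is smooth on $\ms$. We use it as a conformal factor and then rescale.

If $\scal\not\equiv0$, take $\sigma=\chi\,\scal\not\equiv0$, where $0\leq\chi\leq1$ is compactly supported in $\ms$. If $\scal\equiv0$, choose such a $\chi$ with $\chi\ric\not\equiv0$. Replace $g$ by $g-s\chi\ric$, and let $\sigma$ be the new scalar curvature. The first eigenvalue vanishes at $s=0$, and its derivative there is $\vol(M)^{-1}\int\chi|\ric|^2>0$. So any small $s>0$ works.

Let $r$ be a regularised distance to $S$. Thus $r$ is smooth on $\ms$, is comparable to $\operatorname{dist}_{g_0}(\cdot,S)$, and satisfies $|\nabla r|_g\leq1$. Put $\alpha=1/(2n)$.

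\begin{lemma}\label{lem:u}
There is a smooth function $u$ on $\ms$ with $-\Delta_gu+\frac14u=r^{\alpha-3}$ and $u\asymp r^{\alpha-1}$.
\end{lemma}

\begin{proof}
The Green's function of $-\Delta_g+\frac14$ on $M$ satisfies $G(x,y)\asymp d(x,y)^{2-n}$, by \cite{lsw63} and the Harnack inequality. Since $S$ is a finite union of simplices of dimension at most $n-3$,
\[
\vol\bigl(B(x,\rho)\cap\{r<s\}\bigr)\leq C\rho^{n-3}s^3\qquad\text{for }0<s\leq\rho .
\]
Hence $\int_{B(x,\rho)}r^{\alpha-3}\leq C\rho^{n-3+\alpha}$ for all $x$ and $\rho$. Set $u(x)=\int G(x,y)\,r(y)^{\alpha-3}\,dy$.

The ball around $x$ whose radius is half the distance to $S$ contributes an amount $\asymp r(x)^{\alpha-1}$. Outside this ball, the dyadic shell of radius $\rho$ contributes at most $C\rho^{\alpha-1}$. These contributions sum to at most $Cr(x)^{\alpha-1}$. The function $u$ is smooth on $\ms$ by elliptic regularity.
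\end{proof}

For small $\delta>0$, define
\[
\phi=(\delta^{1-\alpha}u)^{1/(n-2)},\qquad\tilde g=\phi^2g,\qquad\xi=|\nabla\log u|_g .
\]
Up to a constant, $\tilde g=(\sqrt u)^{4/(n-2)}g$. Therefore
\begin{equation}\label{eq:sctilde}
\phi^2\scal_{\tilde g}=\scal_g-\frac{a_n}2\frac{\Delta u}u+\frac{a_n}4\xi^2\geq c\,r^{-2}+\frac{n-1}{n-2}\,\xi^2
\end{equation}
for some $c>0$. Here we used Lemma \ref{lem:u} and $\scal_g\geq1>a_n/8$. The metric $\tilde g$ need not be complete. The term $\xi^2$ will compensate for this.

\subsection{Proof of Theorem \ref{thm:trunc}}
For every $\epsilon>0$ there are $K>1$ and a smooth function $\psi_1\colon[1,K)\to[0,\infty)$ which vanishes near $1$, tends to $\infty$ at $K$, and satisfies
\begin{equation}\label{eq:ode}
0\leq\psi'(y)\leq\epsilon\bigl(\psi(y)^2+y^{-2}\bigr).
\end{equation}
To find it, solve $\psi'=\epsilon(\psi^2+\chi y^{-2})$ with $\psi(1)=0$, where $\chi$ is a cutoff which vanishes near $1$. For $b>0$, the function $\psi_b(y)=b^{-1}\psi_1(y/b)$ satisfies \eqref{eq:ode} on $[b,Kb)$.

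Put $\kappa=(n-1)/(n-2)$ and $\beta=\kappa(1-\alpha)$. Then $u^\kappa\asymp r^{-\beta}$. Also $\beta>1$, because $\alpha<1/(n-1)$; this is where codimension three is used. On the interior of the band
\[
\mathcal B=\{K^{-1/(\beta-1)}\delta\leq r\leq K\delta\},
\]
define a smooth function by
\[
h=\begin{cases}
\psi_\delta(r),& r\geq\delta,\\
-u^\kappa\,\psi_{\delta^{1-\beta}}(r^{1-\beta}),& r\leq\delta ,
\end{cases}
\qquad\text{and put }\mu=h/\phi .
\]
Then $\mu\to+\infty$ at the face $r=K\delta$, and $\mu\to-\infty$ at the face nearer to $S$. By Sard's theorem, we may choose $\delta$ so that both faces are smooth.

We claim that
\begin{equation}\label{eq:grad}
\phi\,|\nabla\mu|_g\leq|h|\,\xi+C\epsilon\,(h^2+r^{-2}),
\end{equation}
with $C$ independent of $\epsilon$ and $\delta$. Where $r\geq\delta$, this follows from \eqref{eq:ode} and $|\nabla\log\phi|=\xi/(n-2)$. Where $r\leq\delta$, the function $\mu$ is a constant multiple of $u\psi(r^{1-\beta})$, with $\psi=\psi_{\delta^{1-\beta}}$. Differentiating $u$ gives the term $|h|\xi$. Differentiating $\psi$ gives at most
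\[
u^\kappa(\beta-1)r^{-\beta}\,\epsilon\bigl(\psi^2+r^{2\beta-2}\bigr)\leq C\epsilon\,(h^2+r^{-2}).
\]
This proves the claim.

Now combine \eqref{eq:sctilde} and \eqref{eq:grad} with $2|h|\xi\leq\frac{n-1}{n-2}\xi^2+\frac{n-2}{n-1}h^2$. We get
\[
\phi^2\bigl(\scal_{\tilde g}+\mu^2-2|\nabla\mu|_{\tilde g}\bigr)\geq(c-2C\epsilon)\,r^{-2}+\Bigl(\frac1{n-1}-2C\epsilon\Bigr)h^2 .
\]
Fix $\epsilon$ so that both coefficients are positive. This fixes $K$, independently of $\delta$. On $\mathcal B$ we then have $r\asymp\delta$, so $\phi\asymp1$ and $\tilde g\asymp g_0$. Thus \eqref{eq:riccati} holds with $\lambda_0=c'\delta^{-2}$, for some $c'>0$ independent of $\delta$.

Apply Proposition \ref{prop:bubble} to $(\ms,\tilde g)$ with $P_+=\{r\geq K\delta\}$, and take $W=W_+$. For small $\delta$, this domain has all the required properties. \qed

\section{Spin fillings of three-manifolds}\label{sec:fill}

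We now construct the caps needed for Proposition \ref{prop:cut}.

\begin{theorem}\label{thm:fill}
Let $Y$ be a closed positive spin three-manifold over a space $Z$ which is homotopy equivalent to a graph. Then $Y$ is the boundary, over $Z$, of a positive spin four-manifold $V$ with a product collar. If the map on $Y$ is constant, the map on $V$ may be taken constant.
\end{theorem}

Every oriented three-manifold has a spin structure, so the theorem also provides fillings in the oriented setting.

By Bamler and Kleiner \cite{bk19}, any two psc metrics on a closed oriented three-manifold are joined by a path of psc metrics. Together with Lemmas \ref{lem:conf} and \ref{lem:glue}, this shows that any two positive metrics are joined by a positive cylinder. We are therefore free to change the positive metric on $Y$, and we shall do so without comment.

\subsection{Spherical space forms}
A circle action on a connected spin manifold is \emph{even} if it lifts to the spin structure, and \emph{odd} otherwise. For a torus action, parity is a homomorphism from the lattice of one-parameter subgroups to $\ZZ/2$. An action is odd if the fixed set of $-1\in S^1$ has a component of codimension two, because rotation of a plane through $\pi$ lifts to an element of order four in the spin group.

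\begin{lemma}\label{lem:odd}
Let $Y=S^3/\Gamma$ be a spherical space form with a spin structure. Then $Y$ has an effective isometric circle action which is odd and has finite isotropy groups. If $\Gamma$ is cyclic and non-trivial, the isotropy groups can be taken to have order less than $|\Gamma|$.
\end{lemma}

\begin{proof}
Let $Y=L(p,q)$ with $0<q<p$. The torus $\RR^2/\bigl(\ZZ^2+\ZZ(\frac1p,\frac qp)\bigr)$ acts effectively on $Y$. The subgroup $(0,1)$ fixes a core circle and rotates its normal plane once, so it is odd. Hence one of the primitive vectors $(\frac1p,\frac qp)$ and $(\frac1p,\frac{q-p}p)$ is odd. The corresponding action is free along one core circle. Along the other it has isotropy of order $q$ or $p-q$. For $Y=S^3$, one of the two Hopf-type actions with weights $(1,1)$ and $(1,2)$ is odd, for the same reason.

Suppose that $\Gamma$ is not cyclic. It is conjugate in $\mathrm O(4)$ to a subgroup of $\mathrm U(2)$; see \cite[\S4]{sco83}. The Hopf action therefore induces an effective circle action on $Y$ with finite isotropy groups. Its quotient is the orbifold $S^2/\bar\Gamma$, where $\bar\Gamma\subset\SO(3)$ is the image of $\Gamma$. The group $\bar\Gamma$ is not cyclic, since otherwise $\Gamma$ would be abelian and hence cyclic. So $\bar\Gamma$ has even order, and some orbit has an isotropy group of even order. The element $-1$ fixes this orbit, so the action is odd.
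\end{proof}

\begin{lemma}\label{lem:sph}
Every spin spherical space form bounds a positive spin four-manifold with a product collar.
\end{lemma}

\begin{proof}
Let $D$ be a rotationally symmetric disc of non-negative curvature which is cylindrical near its boundary. The sphere $S^3$ bounds a four-ball with a torpedo metric. For any other $Y$, use the action of Lemma \ref{lem:odd} to form the orbifold
\[
V_0=(Y\times D)/S^1 ,
\]
with the quotient metric. By O'Neill's formula, $V_0$ has non-negative sectional curvature. At every point, the plane in $TY$ orthogonal to the orbit is horizontal, and its image has curvature at least one. So $V_0$ is psc. It is a product near its boundary, which is diffeomorphic to $Y$.

The singular points of $V_0$ are isolated and correspond to the exceptional orbits. An orbit with isotropy of order $m$ gives a cone over a lens space with fundamental group $\ZZ/m$.

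The complement of the zero section is $Y\times(0,1]$, and a meridian of the zero section is a principal orbit. The spin structure of $Y$ extends across the regular part of the zero section, because the action is odd. Indeed, of the two spin structures on $\RR^2\times(\RR^2\backslash\{0\})$, the one that extends over $\RR^4$ is the one for which rotation is odd.

The Gromov--Lawson construction \cite{gl80} at a point is equivariant under isometries fixing that point. We apply it to open each singular point into a psc cylinder. This gives a psc spin bordism, with product collars, from $Y$ to a union of lens spaces. If $Y$ is a lens space, their fundamental groups are smaller than that of $Y$. Induction proves the lemma for lens spaces, and the general case follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:fill}}
We may assume that $Y$ is connected. By Lemma \ref{lem:conf} it admits a psc metric. By Perelman's work, it is then a connected sum of spherical space forms and copies of $S^1\times S^2$; see \cite{mar12}. Its spin structure is a sum of spin structures on the summands.

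Fill the spherical summands using Lemma \ref{lem:sph}. Fill each $S^1\times S^2$ by $S^1\times B^3$, with a torpedo metric on $B^3$; both spin structures extend. Now attach $1$-handles to form the boundary connected sum $V$. The trace of a surgery of codimension at least three carries a psc metric with product collars \cite{gaj87}. So $V$ is positive, by Lemma \ref{lem:glue}.

The homomorphism $\pi_1(Y)\to\pi_1(Z)$ kills the finite free factors, because $\pi_1(Z)$ is free. It therefore extends to $\pi_1(V)$, trivially on the fillings of the spherical summands. Since $Z$ is aspherical, the map extends to $V$. The last assertion is clear. \qed

\section{Positive four-manifolds over a $2$-complex}\label{sec:four}

In this section we make the map from a positive four-manifold to a $2$-complex null-homotopic. For a disconnected manifold, this means null-homotopic on each component. We begin with graphs, where no quantitative hypothesis is needed.

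\subsection{Splitting a free group}

\begin{lemma}\label{lem:split}
Let $N$ be a closed connected oriented Riemannian four-manifold whose fundamental group $F$ is free and non-trivial. Then $N$ contains a closed connected two-sided stable minimal hypersurface $Y$ with the following properties. The map $\pi_1(Y)\to F$ is trivial, and the fundamental group of each component of $N_Y$ maps onto a free group of rank less than that of $F$.
\end{lemma}

\begin{proof}
The universal cover $\tilde N$ has more than one end, so $H_3(\tilde N;\ZZ)\cong H^1_c(\tilde N;\ZZ)\neq0$. Call a compactly supported integral $3$-cycle \emph{essential} if it is not null-homologous. Let $m$ be the infimum of the masses of essential cycles.

We first show that $m$ is attained. Fix an $F$-invariant smooth triangulation. Given an essential cycle of mass at most $m+1$, choose a finite subcomplex containing it, and minimise mass in its homology class in that subcomplex \cite{ff60}. These subcomplexes have only finitely many local models. The isoperimetric inequality therefore gives a lower density bound for the minimiser which is independent of the subcomplex. So the minimiser is a sum of cycles with disjoint supports of uniformly bounded diameter, and one of them is essential.

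After translating by $F$, we obtain a minimising sequence in one fixed finite subcomplex. The compactness theorem gives an essential cycle $\tilde Y$ of mass $m$. It minimises mass in its homology class, so it is a smooth embedded hypersurface with multiplicities. By the definition of $m$, it is connected and has multiplicity one. Since $\tilde N$ is simply connected, $\tilde Y$ bounds a domain $E$. Both $E$ and its complement $E^c$ are unbounded.

Next we show that any translate $\tilde Y'=\partial E'$ of $\tilde Y$ which meets $\tilde Y$ is equal to it. If $E\cap E'$ or $E^c\cap E'^c$ is bounded, then $E\cap E'^c$ and $E^c\cap E'$ are both unbounded. So, after possibly replacing $E'$ by its complement, we may assume that $E\cap E'$ and $E^c\cap E'^c$ are unbounded. Then $E\cap E'$ and $E\cup E'$ have essential boundaries, and
\[
|\partial(E\cap E')|+|\partial(E\cup E')|\leq|\partial E|+|\partial E'|=2m .
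\]
Hence $\partial(E\cap E')$ also has mass $m$, so it is a smooth connected minimal hypersurface. It is contained in $\tilde Y\cup\tilde Y'$, so by unique continuation it equals one of the two. Thus one of $E$ and $E'$ contains the other. The maximum principle now gives $\tilde Y=\tilde Y'$.

The stabiliser of the compact set $\tilde Y$ is finite, hence trivial. So $\tilde Y$ projects diffeomorphically onto an embedded two-sided stable minimal hypersurface $Y\subset N$, and $\pi_1(Y)\to F$ is trivial.

The group $F$ acts on the tree dual to the translates of $\tilde Y$, with trivial edge stabilisers and one orbit of edges. The vertex stabilisers are the images of the fundamental groups of the components of $N_Y$. If $Y$ is non-separating, this gives $F=F_1*\ZZ$. If $Y$ is separating, it gives $F=F_1*F_2$. In the second case neither factor is trivial, since otherwise a lift of one side of $Y$ would be a compact domain bounded by $\tilde Y$. In both cases the ranks drop.
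\end{proof}

\begin{prop}\label{prop:graph}
Let $Z$ be homotopy equivalent to a graph. Every closed positive four-manifold over $Z$ is positively bordant over $Z$ to one whose map is null-homotopic.
\end{prop}

\begin{proof}
Let $N$ be connected, and let $F$ be the image of $\pi_1(N)$ in $\pi_1(Z)$. It is a finitely generated free group, and we use induction on its rank. If $F$ is trivial, the map is null-homotopic.

Otherwise, pass to a psc metric by Lemmas \ref{lem:conf} and \ref{lem:glue}. The kernel of $\pi_1(N)\to F$ is normally generated by finitely many embedded circles. Perform surgery on them, choosing framings compatible with the spin structure if there is one. These surgeries have codimension three, so their trace is a psc bordism over $Z$ \cite{gaj87}. We may thus assume that $\pi_1(N)=F$.

The hypersurface $Y$ of Lemma \ref{lem:split} is admissible, and its map to $Z$ can be homotoped to a constant. By Theorem \ref{thm:fill}, it bounds a connected positive manifold $V$ with the constant map. Apply Proposition \ref{prop:cut}. Capping off with $V$ does not enlarge the images of the fundamental groups of the components of $N_Y$. So every component of the resulting manifold has image of smaller rank.
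\end{proof}

\subsection{Cutting over the $2$-cells}
Let $S$ be a finite simplicial complex of dimension at most two. Define $\tau\colon S\to[0,1]$ to be zero on the $1$-skeleton, and three times the smallest barycentric coordinate on each $2$-simplex. Put
\[
S'=\{\tau<3/4\},\qquad S''=\{\tau>1/4\}.
\]
Then $S'$ deformation retracts onto the $1$-skeleton, $S''$ is a disjoint union of open discs, and $S'\cap S''$ is a disjoint union of annuli.

\begin{theorem}\label{thm:null}
Let $N$ be a closed positive four-manifold with a map $\rho\colon N\to S$. Suppose that there are a smooth function $t$ on $N$ and a constant $L>0$ with
\[
|t-\tau\circ\rho|<\tfrac1{12},\qquad|\nabla t|\leq L,\qquad\lambda(N)>54\pi^2L^2 .
\]
Then $N$ is positively bordant over $S$ to a manifold whose map is null-homotopic.
\end{theorem}

\begin{proof}
After adding a small constant to $t$, we may assume that $1/3$ and $2/3$ are regular values. Let $\hat g=e^{-2f/3}g$ be the psc metric of Lemma \ref{lem:conf}. It is joined to $g$ by a positive cylinder. On $\{1/3<t<2/3\}$, put
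\[
\psi=9\pi L\cot\bigl(\pi(3t-1)\bigr),\qquad\mu=e^{f/3}\psi .
\]
Then $|\nabla\psi|_g\leq27\pi^2L^2+\psi^2/3$. Using \eqref{eq:hat}, we find
\begin{align*}
e^{-2f/3}\bigl(\scal_{\hat g}+\mu^2-2|\nabla\mu|_{\hat g}\bigr)
&\geq\lambda(N)+\tfrac13|\nabla f|^2+\psi^2-\tfrac23|\psi||\nabla f|-2|\nabla\psi|\\
&\geq\lambda(N)+\tfrac23\psi^2-2|\nabla\psi|\\
&\geq\lambda(N)-54\pi^2L^2>0 .
\end{align*}
Proposition \ref{prop:bubble} gives an admissible hypersurface $Y$. It divides $N$ into domains $N'\subset\{t<2/3\}$ and $N''\subset\{t>1/3\}$. We have $\rho(N')\subset S'$ and $\rho(N'')\subset S''$, so $\rho(Y)\subset S'\cap S''$.

By Theorem \ref{thm:fill}, $Y$ bounds a positive manifold over $S'\cap S''$. By Proposition \ref{prop:cut}, $N$ is then positively bordant over $S$ to the disjoint union of a closed manifold over $S''$ and a closed manifold over $S'$. The map on the first is null-homotopic, and Proposition \ref{prop:graph} applies to the second.
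\end{proof}

\section{Proof of Theorems \ref{thm:A}--\ref{thm:D}}\label{sec:final}

We shall use the bordism theorem for psc metrics, which rests on the surgery theorem of Gromov--Lawson \cite{gl80} and Schoen--Yau \cite{sy79}; see \cite[\S4]{rs01}. Let $M$ be closed and connected, of dimension $n\geq5$. If $M$ is spin, it admits a psc metric if and only if $[M]\in\Omega_n^{\Spin}(B\pi)$ is psc. If $M$ is oriented and totally non-spin, it admits a psc metric if and only if $[M]\in\Omega_n^{\SO}(B\pi)$ is psc.

Below, $\Omega_n$ stands for either bordism theory. The psc classes form a subgroup.

\subsection{The filling with the constant map}

\begin{lemma}\label{lem:mirror}
Write $M=W\cup_\Sigma C$, where $W$ is positive. Let $Z$ be a connected space with a map to $B\pi$, and suppose that the classifying map of $M$, restricted to $C$, factors through $Z$ up to homotopy. Assume that either $\Sigma\to Z$ is null-homotopic, or $\Sigma$ is positive and is positively bordant over $Z$ to a manifold whose map is null-homotopic. Then $[M]$ is the sum of a psc class and a class in the image of $\Omega_n(Z)\to\Omega_n(B\pi)$.
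\end{lemma}

\begin{proof}
Let $T$ be the positive bordism, from $\Sigma$ to $\Sigma'$; in the first case we omit it. After a homotopy, $\Sigma'$ is mapped to the base point of $Z$. Put $W'=W\cup T$ and $C'=(-T)\cup C$. Then $W'$ is positive, $C'$ lies over $Z$, and $W'\cup C'$ is bordant to $M$ over $B\pi$.

Let $W'_0$ be a second copy of $W'$, equipped with the constant map to the base point. The three manifolds $W'$, $W'_0$ and $-C'$ have the same boundary over $B\pi$. Therefore
\[
[M]=[W'\cup(-W'_0)]+[W'_0\cup C'] .
\]
The manifold in the first term is the double of $W'$. It admits a psc metric by Lemmas \ref{lem:glue} and \ref{lem:conf}. The manifold in the second term lies over $Z$.
\end{proof}

\subsection{Dimension five}
Let $S\subset M$ be a non-empty finite complex. Let $U$ be a compact regular neighbourhood of $S$, with a deformation retraction onto $S$ whose final map is $\rho\colon U\to S$. Let $Z$ be obtained from $S$ by joining its components with arcs, without creating new cycles. The inclusion $S\to M$ extends to a map $Z\to M$, and $H_1(Z;\ZZ)=H_1(S;\ZZ)$.

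\begin{proof}[Proof of Theorem \ref{thm:A}]
Adding a vertex to $S$ does not affect the hypotheses or the conclusions, so we may assume that $S$ is non-empty. Fix a smooth metric $g_0$ and a smooth function $t$ on $M$ with $|t-\tau\circ\rho|<1/12$ on $U$. Let $C_0$ be the constant of Theorem \ref{thm:trunc}, and choose $L>\sqrt{C_0}\,\sup|\nabla t|_{g_0}$.

Apply Theorem \ref{thm:trunc} with $\Lambda>54\pi^2L^2$. We obtain a positive domain $W$ whose complement lies in $U$. Its boundary $\Sigma$, with the map $\rho$, satisfies the hypotheses of Theorem \ref{thm:null}. By Lemma \ref{lem:mirror}, $[M]$ is the sum of a psc class and a class from $\Omega_5(Z)$.

It remains to list these classes. Since $\dim Z\leq2$ and $\Omega_3=0$ in both theories, the Atiyah--Hirzebruch spectral sequence has only two terms in total degree five, namely $H_0(Z;\Omega_5)$ and $H_1(Z;\Omega_4)$.

In the oriented case, $\Omega_5^{\SO}$ is generated by $\mathrm{SU}(3)/\SO(3)$ and $\Omega_4^{\SO}$ by $\CP^2$. So $\Omega_5^{\SO}(Z)$ is generated by $\mathrm{SU}(3)/\SO(3)$ and by maps from $S^1\times\CP^2$. These manifolds admit psc metrics, so $[M]$ is psc. The bordism theorem completes the proof of (1).

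In the spin case, $\Omega_5^{\Spin}=0$ and $\Omega_4^{\Spin}$ is generated by $K3$. So every class in $\Omega_5^{\Spin}(Z)$ is represented by $S^1\times K3$, mapped to $Z$ by a loop. By naturality of the spectral sequence, its image in $\Omega_5^{\Spin}(B\pi)$ depends only on the homology class $\gamma\in H_1(M;\ZZ)$ of the loop, and it vanishes when $\gamma=0$. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Suppose that the metric is not Ricci-flat on $\ms$. In case (1), Theorem \ref{thm:A}(1) gives a psc metric on $M$, a contradiction. In the other two cases, it is enough by the bordism theorem to show that the class $\gamma$ of Theorem \ref{thm:A}(2) vanishes. This is immediate in case (2).

In case (3), let $x\in H^1(M;\ZZ)=H^1(B\pi;\ZZ)$. The characteristic number $x\cup p_1$ vanishes on any closed psc spin five-manifold over $B\pi$. Indeed, an area-minimising hypersurface dual to $x$ is spin and admits a psc metric \cite{sy79}, so it has $p_1=0$ by the Lichnerowicz theorem. Evaluating on $[M]-\gamma\times[K3]$ gives $48\langle x,\gamma\rangle=0$. This holds for every $x$, and $H_1(M;\ZZ)$ is torsion-free, so $\gamma=0$.
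\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
We may assume that $S$ is non-empty, since otherwise $M$ is psc. Suppose that $\scal\geq1$ on $\ms$. Choose a smooth proper function $s\geq0$ on $\ms$ with $|\nabla s|\leq1$. For large $b$, the set $\{s\geq b\}$ lies in $U$. Choose such a $b$ so that $b$ and $b+4\pi$ are regular values.

On the band between these levels, put $\mu=\frac12\cot\frac{s-b}4$. Then $2|\nabla\mu|\leq\frac14+\mu^2$, so \eqref{eq:riccati} holds. Proposition \ref{prop:bubble} gives a compact positive domain $W$, with positive boundary, whose complement lies in $U$. Since $S$ is a graph, Proposition \ref{prop:graph} applies to $\partial W$. Now apply Lemma \ref{lem:mirror} and conclude as in the proof of Theorem \ref{thm:A}.
\end{proof}

\subsection{Singular sets with no essential loops}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Again we may assume that $S$ is non-empty. In both cases there is a compact positive domain $W\subset\ms$ whose complement lies in a regular neighbourhood $U$ of $S$. In case (1), this follows from Theorem \ref{thm:trunc}. In case (2), it follows from Chen's result \cite[Proposition 1.11]{chen26}. That result states that a connected orientable non-compact manifold of dimension $3\leq n\leq7$ with a complete psc metric is exhausted by compact smooth domains, each of which admits a psc metric with minimal boundary.

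Since $B\pi$ is aspherical and every loop in $U$ is contractible in $M$, the classifying map is null-homotopic on $U$. So Lemma \ref{lem:mirror} applies with $Z$ a point. Thus $[M]$ is the sum of a psc class and a class from $\Omega_n$.

The groups $\Omega_5^{\Spin}$, $\Omega_6^{\Spin}$, $\Omega_7^{\Spin}$, $\Omega_6^{\SO}$ and $\Omega_7^{\SO}$ vanish, and the generator of $\Omega_5^{\SO}$ is psc. Hence $[M]$ is psc, and the bordism theorem gives a psc metric on $M$.
\end{proof}

\end{document}
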